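\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{rmk}[tm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\dR}{{\rm dR}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\epf}{\hspace*{\fill}$\Box$\medskip}

\title{Non-Abelian Hodge theory in positive characteristic\\ for symplectic varieties of Hitchin type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

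\begin{abstract}
Let $Z$ be a symplectic variety with a contracting $\C^*$-action of weight one, whose affine reduction is a proper Lagrangian fibration over an affine space. We deform $Z$ to a symplectic variety $Z^{\dR}$ with no complete curves and no nonconstant functions. We show that, modulo every large prime, $Z^{\dR}$ is again a proper Lagrangian fibration, with the same perverse Leray filtration as $Z$. If $Z$ has no function of weight one, this fibration is generically an \'etale form of the Frobenius twist of $Z$. No modular interpretation of $Z$ is assumed.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The main result}

The non-Abelian Hodge theory of a curve involves three varieties: the moduli spaces of Higgs bundles, of connections, and of local systems. The Hitchin map endows the cohomology of the first with a perverse Leray filtration. The theorem ``$P=W$'' identifies it with the halved weight filtration of the third. It was proved in rank two in \cite{A1}, in every rank in \cite{MS,HMMS}, and for reductive groups and generic punctured curves in \cite{Su}.

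In \cite{Ex}, de Cataldo, Hausel and Migliorini found the same exchange for the Hilbert schemes of points of the cotangent bundle of an elliptic curve. They isolated three properties which these share with moduli of Higgs bundles, and they asked whether every variety $Z$ with these properties has a partner. Behind this lies a basic question: how much of non-Abelian Hodge theory is a consequence of the symplectic geometry of $Z$ alone?

In this paper we answer that question for the core of the theory in characteristic $p$. For a curve, the characteristic polynomial of the $p$-curvature defines a second Hitchin map, on the moduli space of connections \cite{LP}. This map is proper, and it is a twisted form of the Hitchin map of the Frobenius twist of the curve. This was proved over the locus of smooth spectral curves in \cite{BB} and over the whole base in \cite{Gr}; see \cite{CZ} for the twisted form statement for other groups. The resulting comparison in cohomology is due to de Cataldo and Zhang \cite{dCZ}, and it is applied to $P=W$ in \cite{dCMSZ}. All of these results start from the $p$-curvature of a connection on a curve. A general $Z$ comes with neither.

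We call $Z$ {\em of Hitchin type} if it has the three properties of \cite[\S4.4]{Ex} and the target of its affine reduction $h:Z\to A$ is nonsingular. Given an ample line bundle on $Z$, we construct a symplectic variety $Z^{\dR}$ which degenerates to $Z$, as connections degenerate to Higgs fields. Over $\C$, it has no complete curves and no nonconstant functions. The main result, Theorem \ref{main}, says that the following holds modulo every sufficiently large prime $p$.
\begin{enumerate}
\item The affine reduction of $Z^{\dR}$ is a projective Lagrangian fibration
\[
h^{\dR}:Z^{\dR}\longrightarrow A^{(p)}
\]
onto the Frobenius twist of $A$. We call it the {\em $p$-Hitchin map}.
\item The natural isomorphism $H^*(Z,\Q_\ell)\simeq H^*(Z^{\dR},\Q_\ell)$ exchanges the perverse Leray filtrations of $h$ and of $h^{\dR}$.
\item If $A$ has no coordinate of weight one, then over a dense open subset of $A^{(p)}$ the map $h^{\dR}$ is \'etale locally isomorphic to the Frobenius twist of $h$.
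\end{enumerate}
No ordinarity assumption is made on the fibers.

We find the fibers of $h^{\dR}$ first and the functions afterwards. Magnifying the degeneration along a smooth fiber of $h$ produces a twisted cotangent bundle of that fiber. In characteristic $p$, such a bundle is fibered in Abelian varieties. The obstruction to deforming them into $Z^{\dR}$ is governed by the de Rham class of the symplectic form. The key point is that, for reasons of weight, this class becomes torsion modulo $p$.

Two ingredients are adapted from earlier work. The deformation of $Z$ is a version of the twistor deformation of Kaledin \cite{Ka}, for varieties whose structure sheaf has higher cohomology. The obstruction argument is a crystalline form of those of Bloch \cite{Bl} and Voisin \cite{Vo}.

Our partner is of de Rham type. We do not construct the Hodge--Tate variety asked for in \cite{Ex}, and we do not compare the singular fibers of the two maps. We return to these points in \S\ref{spec}.

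\subsection{Notation}

A tensor $s$ on a $\Gm$-variety has {\em weight} $w$ if $t^*s=t^ws$. The weight $w$ part of a representation $M$ is $M_w$. The coordinate $\hbar$ on $\A^1$ has weight one. For a scheme $V$ over $\A^1$ we write $V_n$ for its reduction modulo $\hbar^n$. Differential forms and de Rham cohomology on $V$ are relative to $\A^1$.

In characteristic $p$, the superscript $(p)$ denotes the Frobenius twist relative to the base at hand. We identify $\cO(A^{(p)})$ with the ring $\cO(A)^p$ of $p$-th powers. For the Cartier operator and for $p$-curvature see \cite{Katz}; for crystalline cohomology see \cite{BO}.

The perverse Leray filtration of a map $h$ onto a base of dimension $m$ is the perverse filtration of the complex $Rh_*\Q_\ell[m]$. We denote it by $\mathscr P$.

\section{Varieties of Hitchin type and their de Rham deformation}

\subsection{The cohomology of the structure sheaf}

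For the remainder of the paper, $Z$ is a connected nonsingular quasi-projective complex variety of dimension $2m$ such that:
\begin{enumerate}
\item $Z$ carries a $\Gm$-action and a symplectic form $\omega$ of weight one;
\item $\cO(Z)=\C[f_1,\ldots,f_m]$ is a polynomial ring, with $f_i$ of weight $d_i\geq1$;
\item the map $h:Z\to A=\Spec\cO(Z)$ is proper, with fibers of dimension $m$.
\end{enumerate}
The map $h$ is flat and Lagrangian \cite[\S4.4]{Ex}, and its smooth fibers are torsors under Abelian varieties. Every point of $Z$ has a limit as $t\to0$, and the fixed locus is projective. Let $E$ be the vector field of the action and set $\theta=\iota_E\omega$, so that $d\theta=\omega$. The Hamiltonian field $X_f$ is defined by $\iota_{X_f}\omega=df$.

We fix a linearized ample line bundle $L$. After passing to a power, $L$ is very ample and $H^{>0}(Z,L^N)=0$ for $N\geq1$.

We use the theorem of Matsushita \cite{Ma}; see \cite{Sc} for the noncompact case. It states that $df\mapsto\iota_{X_f}c_1(L)$ extends to an isomorphism of algebras
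\begin{equation}\label{mats}
\Omega^*(A)\simeq H^*(Z,\cO).
\end{equation}
This isomorphism lowers the weight of a $j$-form by $j$. In particular, $H^*(Z,\cO)$ has no negative weights.

\begin{lm}\label{bound}
Let $V$ be a nonsingular quasi-projective $\Gm$-variety over a field, in which every point has a limit as $t\to0$. Let $\mathcal E$ be an equivariant vector bundle. Then the weights of $H^*(V,\mathcal E)$ are bounded below.
\end{lm}
\pf
We follow \cite{Te}. Filter $V$ by the attracting strata $S$ of the fixed components, with normal bundles $N$. The local cohomology of $\mathcal E$ along $S$ is filtered by the sheaves $\mathcal E|_S\otimes\det N\otimes{\rm Sym}^jN$. The stratum $S$ is affine over its fixed component, with functions of nonnegative weight. Along that component, the sections of $N$ have positive weight.
\epf

\subsection{The family $\cZ\to\A^1$}

\begin{pr}\label{family}
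There are a quasi-projective $\Gm$-variety $\cZ$, a smooth equivariant map $\hbar:\cZ\to\A^1$ with zero fiber $Z$, and an ample linearized extension of $L$ to $\cZ$, with the following properties.
\begin{enumerate}
\item Every point of $\cZ$ has a limit in $Z$ as $t\to0$.
\item Cover $\cZ$ by invariant affine open sets with homogeneous frames of $L$, and let $g_{ab}$ be the transition functions. There are $1$-forms $\alpha_a$ of weight one with
\begin{equation}\label{alpha}
\alpha_a-\alpha_b=\hbar\dlog g_{ab}.
\end{equation}
The form $\omega=d\alpha_a$ is symplectic and extends the given one.
\item Under {\rm(\ref{mats})}, the Bockstein map $H^j(Z,\cO)\to H^{j+1}(Z,\cO)$ of $\cZ_2$ is, up to sign, the de Rham differential of $A$.
\end{enumerate}
\end{pr}
\pf
{\em The formal family.} Let $V\subseteq Z$ be an invariant affine open set. Consider the group of pairs $(\varphi,g)$, where $\varphi\equiv1$ mod $\hbar$ is an equivariant automorphism of $V[[\hbar]]$, $g$ is a homogeneous unit, and
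\[
\varphi^*\theta=\theta+\hbar\dlog g.
\]
Every homogeneous unit $g\in\cO(V)$ occurs in such a pair. Indeed, define $\xi$ by $\iota_\xi\omega=\dlog g$. The function $\iota_\xi\theta=-E(g)/g$ is constant. Hence $\mathcal L_\xi\theta=\dlog g$ and $\mathcal L_\xi^2\theta=0$, and we may take $\varphi=\exp(\hbar\xi)$.

The pairs with $g\equiv1$ mod $\hbar$ form a pro-unipotent group. Its Lie algebra consists of the pairs $(\zeta,\psi)$ of weight zero, divisible by $\hbar$, with $\mathcal L_\zeta\theta=\hbar\,d\psi$. Set $H=\hbar\psi-\iota_\zeta\theta$ and write $H=\sum\hbar^jH_j$, with $H_j$ of weight $1-j$. Then
\[
\zeta=X_H,\qquad \psi=\sum_j j\,\hbar^{j-1}H_j.
\]
So the Lie algebra is identified with the series $H$ of weight one divisible by $\hbar^2$. Its graded pieces are the $\cO(V)_{1-j}$, $j\geq2$. Conjugation by any pair acts trivially on them.

On double overlaps, choose pairs lifting the transition functions of $L$. The successive obstructions to correcting them to a cocycle lie in the groups $H^2(Z,\cO)_{1-j}$, $j\geq2$, which vanish. We obtain a formal deformation $\widehat\cZ$ with $L$ and the $\alpha_a$. Its Kodaira--Spencer class is $\omega$-dual to $\pm c_1(L)$. This gives (3) on functions. It then holds in general, for the Bockstein map is a derivation of square zero.

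{\em Algebraization.} Take homogeneous sections of $L$ which immerse $Z$ in $\mathbb P^r$, and lift them to homogeneous sections over $\widehat\cZ$. They generate a graded $\C[\hbar]$-domain $T=\bigoplus T_N$. The module $T_N$ is generated in weights at most $cN$, for a constant $c$. Hence
\[
{\rm rank}\,T_N\leq\sum_{w\leq cN}\dim H^0(Z,L^N)_w=O(N^{2m}).
\]
Thus the normalization $\overline\cZ$ of ${\rm Proj}\,T$ has dimension at most $2m+1$.

The regular formal scheme $\widehat\cZ$ maps to $\overline\cZ$. At a closed point of $Z$, the map on completed local rings is a surjection from a domain of dimension at most $2m+1$ onto a ring of dimension $2m+1$. It is therefore an isomorphism. So $Z$ is open in the zero fiber of $\overline\cZ$, and $\widehat\cZ$ is the completion along it.

Let $\cZ\subseteq\overline\cZ$ be the constructible set of points with limit in $Z$. We check that it is open. Suppose $x$ specializes to $x_0\in\cZ$. Then the limit of $x$ specializes to a point reached from the limit of $x_0$ by a descending chain of orbits in the zero fiber. An orbit of the zero fiber with an end in $Z$ lies in $Z$, and so does its limit as $t\to0$. Hence the whole chain lies in $Z$, and $x\in\cZ$.

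A closed invariant subset of $\cZ$ which misses $Z$ is empty. Hence $\hbar$ is smooth on $\cZ$. By Lemma \ref{bound}, for every equivariant bundle $\mathcal E$ and every $w$,
\begin{equation}\label{alg}
H^0(\cZ,\mathcal E)_w=H^0(\cZ_n,\mathcal E)_w\qquad\hbox{for }n\gg0.
\end{equation}
The $\alpha_a$ define a homogeneous formal section of the Atiyah extension of $L$, so they are algebraic. The degeneracy locus of $\omega$ is closed, invariant and misses $Z$, so it is empty.
\epf

We set $Z^{\dR}=\hbar^{-1}(1)$. The action identifies $\cZ\setminus Z$ with $Z^{\dR}\times\Gm$.

\begin{rmk}{\rm
By (\ref{alpha}), the ample bundle $L$ has a connection on $Z^{\dR}$. So the complex variety $Z^{\dR}$ contains no complete curve. By (3), a function on $\cZ$ restricts to a constant on $Z$. Hence $\cO(\cZ)=\C[\hbar]$ and $\cO(Z^{\dR})=\C$. The model to keep in mind is the cotangent bundle of an elliptic curve. It deforms to the universal vector extension of the curve, which is biholomorphic to $\C^*\times\C^*$.
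}\end{rmk}

\subsection{The class of $\omega$ modulo $p$}\label{modp}

We spread out the preceding data over a finitely generated subring $\Lambda\subset\C$. After localizing $\Lambda$, properties (1)--(3) of $Z$, the isomorphism (\ref{mats}) and Proposition \ref{family} hold in every geometric fiber.

From now on, we fix a map from $\Lambda$ to an algebraically closed field $k$ of characteristic $p>0$, and all varieties are over $k$. Localizing further, we arrange that:
\begin{itemize}
\item the general fiber of $h$ is a Lagrangian Abelian variety, on which $L$ defines a separable polarization;
\item $p>2m+1$ and $p>d_i$ for all $i$; in particular $p\geq5$.
\end{itemize}
One more lower bound on $p$ is imposed in \S\ref{fibers}.

Note that (\ref{alg}) holds over $k$. By Lemma \ref{bound} and (\ref{mats}), $H^*(\cZ,\cO)$ has no negative weights. By Cartier's theorem, $H^j_{\dR}(A)=\Omega^j(A^{(p)})$, and $\Omega^1(A)/d\cO(A)$ is a projective $\cO(A)^p$-module.

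\begin{lm}\label{kill}
If $H^j_{\dR}(A)$ vanishes in weights $\leq w+j$, then $\hbar$ annihilates $H^j(\cZ,\cO)_w$.
\end{lm}
\pf
We use induction on $w$; the group is zero for $w<0$. Let $x\in H^j(\cZ,\cO)_w$. Its restriction to $Z$ is a closed form of weight $w+j$, hence exact. So $x=\partial z+\hbar x'$, where $\partial:H^{j-1}(Z,\cO)\to H^j(\cZ,\cO)$ is the connecting map. We have $\hbar\,\partial z=0$, and $\hbar x'=0$ by induction.
\epf

\begin{pr}\label{torsion}
In $H^2_{\dR}(\cZ)$ we have $[\omega]=\pm\hbar\,c_1(L)$ and $\hbar^{2p}c_1(L)=0$. If all $d_i\geq2$, there is a global $1$-form $\beta$ of weight $p+1$ with $d\beta=\hbar^p\omega$.
\end{pr}
\pf
The first equality restates (\ref{alpha}).

Let $\cZ^{(p)}$ be the Frobenius twist of $\cZ$ over $\A^1$. The twists of the $\alpha_a$ satisfy $\alpha'_a-\alpha'_b=\hbar^p\dlog g'_{ab}$. Choose closed forms $\gamma_a$ of weight $p$ with Cartier images $\alpha'_a$. The Cartier image of $\dlog g_{ab}$ is $\dlog g'_{ab}$. Hence there are functions $\phi_{ab}$ of weight $p$ with
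\[
\gamma_a-\gamma_b-\hbar^p\dlog g_{ab}=d\phi_{ab}.
\]
The \v Cech coboundary $\delta\phi$ is killed by $d$, so it is a cocycle in $\cO_{\cZ^{(p)}}$. It represents $\pm\hbar^pc_1(L)$ in de Rham cohomology.

The module $H^2(\cZ^{(p)},\cO)$ is the base change of $H^2(\cZ,\cO)$ under the Frobenius of $k[\hbar]$. Its part of weight $p$ comes from the parts of weights $0$ and $1$ of $H^2(\cZ,\cO)$. These are killed by $\hbar$, by Lemma \ref{kill}. Thus $\hbar^p[\delta\phi]=0$, and $\hbar^{2p}c_1(L)=0$.

Suppose all $d_i\geq2$. Then $H^2(Z,\cO)$, and hence $H^2(\cZ,\cO)$, vanishes in weights $\leq1$. So we may choose $\phi$ to be a cocycle. The weights of $H^1_{\dR}(A)$ are at least $2p$. Lemma \ref{kill} now gives functions $r_a$ of weight $p+1$ with $\hbar\phi_{ab}=r_a-r_b$. The forms $\hbar^p\alpha_a-\hbar\gamma_a+dr_a$ glue to the desired $\beta$.
\epf

\section{Deforming the fibers of $h$}

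We choose an \'etale map $U\to A$, with $U$ affine and connected, such that $X=Z\times_AU$ is an Abelian scheme over $U$. We write $X_b$ for its fibers, and $\delta_L$ for the degree $L^m\cdot X_b$.

\subsection{Twisted cotangent bundles of Abelian varieties}

Let $T\to X$ be the torsor under $\Omega^1_{X/U}$ whose local sections are the relative connections on $L$. The fields $X_{f_i}$ trivialize the relative tangent bundle. They give affine coordinates $x_1,\ldots,x_m$ on each fiber of $T\to X$, up to translation.

\begin{lm}\label{twisted}
There is a smooth proper $U$-map $y=(y_1,\ldots,y_m):T\to U\times\A^m$ with the following properties.
\begin{enumerate}
\item On each fiber of $T\to X$, the function $y_i-x_i^p$ is affine linear.
\item The zero locus of $y$ is $X^{(p)}$, and it maps to $X$ by the Verschiebung.
\item Each closed fiber of $y$ is an Abelian variety, on which $L$ is a $p$-th power.
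\end{enumerate}
\end{lm}
\pf
Let $X^\natural$ be the group scheme of line bundles in the dual $X^\vee$ equipped with an integrable connection. It is an extension of $X^\vee$ by the invariant $1$-forms \cite{MM}.

The $p$-curvature is a homomorphism from $X^\natural$ to the invariant forms on $X^{(p)}$. On an invariant form $\eta$ it is $\eta^{(p)}-C\eta$, where $C$ is the Cartier operator; in particular it is surjective. By Cartier descent, its kernel is the dual of $X^{(p)}$, and this kernel maps to $X^\vee$ by the Verschiebung. So the $p$-curvature is smooth and proper.

A connection on $t_x^*L\otimes L^{-1}$ is determined by its value at the origin. Choosing a section of $T$ over the origin therefore identifies $T$ with the pull-back of $X^\natural$ under the polarization $X\to X^\vee$. The polarization has degree prime to $p$, and (1) and (2) follow.

Every closed fiber of $y$ is a translate of some $X_b^{(p)}$. The pull-back of $L$ under the Verschiebung is algebraically equivalent to the $p$-th power of $L^{(p)}$. Since ${\rm Pic}^0$ is divisible, we get (3).
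\epf

\subsection{The dilatation $\cW$ and its fibration}

Let $\cW$ be the dilatation of $\cZ\times U$ along the graph $X\subset Z\times U$; see \cite[\S3.2]{BLR}. Explicitly, let $\tilde f_i$ be local lifts of the $f_i$ to $\cZ$, and let $u_i$ be the pull-backs of the $f_i$ to $U$. Then $\cW$ is obtained by adjoining the functions
\[
x_i=(\tilde f_i-u_i)/\hbar.
\]
It is smooth over $U\times\A^1$, and it equals $\cZ\times U$ where $\hbar\neq0$. By Proposition \ref{family}(3), the $x_i$ change modulo $\hbar$ by the cocycle $\pm\iota_{X_{f_i}}\dlog g_{ab}$. Hence $\cW_1\simeq T$.

Fix a closed point $b\in U$, and let $W\to\A^1$ be the fiber of $\cW$ over $b$. As $X_b$ is Lagrangian, the pull-back of $\omega$ to $W$ is divisible by $\hbar$. Set
\[
\sigma=\omega/\hbar.
\]
The Jacobian of $W\to\cZ$ is $\hbar^m$ times a unit, so $\sigma$ is symplectic. Proposition \ref{torsion} gives
\begin{equation}\label{two}
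\hbar\,\bigl([\sigma]\mp c_1(L)\bigr)=0,\qquad \hbar^{2p}[\sigma]=0\qquad\hbox{in }H^2_{\dR}(W).
\end{equation}

\begin{lm}\label{obstruction}
Let $Y\subset W_1$ be a closed fiber of $y$. Then $Y$ is Lagrangian for $\sigma$. Every flat deformation $Y_n\subset W_n$ of $Y$ extends to $W_{n+1}$.
\end{lm}
\pf
Abelian schemes are unobstructed \cite{Oo}. So $Y_n$ has compatible abstract liftings $Y_N$ over $S_N=k[\hbar]/\hbar^N$, for all $N\geq n$. Their Hodge and de Rham cohomology groups are free over $S_N$, and their Hodge spectral sequences degenerate.

For $n\leq N\leq pn$, the $p$-th power of the ideal $(\hbar^n)\subset S_N$ is zero. The ideal therefore has divided powers, with $\gamma_j=0$ for $j\geq p$. By the functoriality of crystalline cohomology, the inclusion $Y_n\to W_n$ induces an $S_N$-linear map
\[
\rho_N:H^2_{\dR}(W_N)\longrightarrow H^2_{\dR}(Y_N).
\]
These maps are compatible with reduction in $N$. For $N\leq p$, the map $\rho_N$ is also the one induced by $Y\to W_1$. We claim that
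\begin{equation}\label{rho}
\rho_{n+1}[\sigma]=0.
\end{equation}

Suppose first that $n\leq p-2$. The class $\rho_p\,c_1(L)$ is the crystalline Chern class of $L|_Y$. It vanishes, because $L|_Y$ is a $p$-th power. By (\ref{two}), $\hbar\,\rho_p[\sigma]=0$. By freeness, $\rho_{p-1}[\sigma]=0$, and (\ref{rho}) follows.

Suppose next that $n\geq3$. By (\ref{two}), $\hbar^{2p}\rho_{pn}[\sigma]=0$. By freeness, $\rho_{pn}[\sigma]$ vanishes modulo $\hbar^{pn-2p}$. Since $p\geq5$, we have $pn-2p\geq n+1$, and (\ref{rho}) follows. The two cases cover every $n\geq1$.

Reducing (\ref{rho}) modulo $\hbar$, we see that the $2$-form $\sigma|_Y$ has zero class, so it is zero. Thus $\sigma$ identifies the normal bundle of $Y$ with $\Omega^1_Y$.

Extend the inclusion locally to maps $\nu_a$ from open subsets of $Y_{n+1}$ to $W_{n+1}$. Their differences are $\hbar^ns_{ab}$, where $s_{ab}$ is a cocycle in $TW_1|_Y$. The obstruction to extending the subscheme $Y_n$ is the normal component of $s$, that is,
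\[
o=\bigl[\,\iota_{s_{ab}}\sigma|_Y\,\bigr]\in H^1(Y,\Omega^1).
\]
On the other hand, $\rho_{n+1}[\sigma]$ is represented by the \v Cech--de Rham cocycle
\[
\bigl(\,0,\ \pm\hbar^n\iota_{s_{ab}}\sigma|_Y,\ \nu_a^*\sigma\,\bigr)\in C^2(\cO)\oplus C^1(\Omega^1)\oplus C^0(\Omega^2).
\]
The first component vanishes because it is quadratic in $\hbar^ns$. By (\ref{rho}) and Hodge degeneration, $\hbar^no=0$ in the free module $H^1(Y_{n+1},\Omega^1)$. Hence $o=0$.
\epf

\begin{pr}\label{fibration}
The functions $y_i$ extend to the $\hbar$-adic completion $\widehat\cW$.
\end{pr}
\pf
Suppose they have been extended to $\cW_n$. The obstruction to the next step lies in $H^1(T,\cO)^{\oplus m}$. By Lemma \ref{twisted}, this is the space of sections of a vector bundle on $U\times\A^m$, whose formation commutes with base change. The value of the obstruction at a closed point $(b,c)$ is the obstruction to extending the subscheme $\{y=c\}\subset W_n$. It vanishes by Lemma \ref{obstruction}.
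\epf

Set $Q=\cO(U)[[\hbar]]$ and $\cY=\{y=0\}\subset\widehat\cW$. This is a smooth proper formal scheme over $Q$ with $\cY_1=X^{(p)}$. By Grothendieck's existence theorem, $\cY$ and its infinitesimal neighborhoods are algebraic subschemes of $\cW_Q$, and the $y_i$ are regular functions on them.

\subsection{From subvarieties to functions}

Let $\cX$ be the formal scheme \'etale over $\widehat\cZ$ which lifts $X\to Z$. Set $R=H^0(\cX,\cO)$ and $R_0=R/\hbar R$. By Proposition \ref{family}(3), we have $R_0\subseteq\cO(U)^p$.

The map $\cY\to\widehat\cZ$ lifts to a map $\nu:\cY\to\cX$. Modulo $\hbar$ it is the Verschiebung, so $\nu$ is finite and flat of degree $p^m$. The norm under $\nu$ of a function $g\in\cO(U)$ lies in $R$ and reduces to $g^{p^m}$.

It follows that $R_0$ is finitely generated and that $\cO(U)$ is finite over it. Hence $R$ is a Noetherian $\hbar$-adically complete domain, and $\nu^*:R\to Q$ is finite. Moreover $\cX$ is proper over $R$, so it algebraizes to a closed subscheme of $\cZ_R$. This subscheme is regular, and its ring of functions is $R$. Let $K\subset K'$ be the fraction fields of $R\subset Q$.

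\begin{lm}\label{degree}
We have $\cX_{K'}=\cY_{K'}$ and $\Frac R_0=k(U)^p$. The degree $[K':K]$ is $p^m$.
\end{lm}
\pf
The scheme $\cX_K$ is regular and proper, with $H^0(\cO)=K$. So it is geometrically irreducible. The closed subschemes $\cY_{K'}\subseteq\cX_{K'}$ of $\cZ_{K'}=\cW_{K'}$ both have dimension $m$. Therefore $\cX_{K'}$ lies in an infinitesimal neighborhood of $\cY_{K'}$. The $y_i$ restrict to nilpotent elements of $H^0(\cX_{K'},\cO)=K'$, hence to zero. This proves the first equality.

Let $d=[k(U):\Frac R_0]$. Both $\cX$ and $Q$ are flat over the discrete valuation ring $R_{(\hbar)}$. Hence $[K':K]=d$, and the degree of $L$ on $\cX_K$ is $d\,\delta_L$. The degree of $L$ on $\cY_{K'}$ is $p^m\delta_L$. So $d=p^m$, and the inclusion $\Frac R_0\subseteq k(U)^p$ is an equality.
\epf

\begin{pr}\label{lift}
We have $R_0=\cO(U)^p$ and $\cO(\cZ)/\hbar=\cO(A)^p$.
\end{pr}
\pf
We show by induction on $n\geq2$ that all of $\cO(A)^p$ lifts to $\cZ_n$, and that all of $\cO(U)^p$ lifts to $\cX_n$. For $n=2$ this is Proposition \ref{family}(3).

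A function $F$ on $\cZ_n$ has an obstruction $o(F)\in H^1(Z,\cO)=\Omega^1(A)$ to being extended. We claim that $o(F)$ modulo $d\cO(A)$ depends only on $F|_Z$. For $G$ on $\cZ_{n-1}$ we have $o(\hbar G)=o(G)$, so it is enough to see that $o(G)$ is exact. If $n=2$, then $o(G)=\pm dG$. If $n>2$, then $G|_Z\in\cO(A)^p$ lifts to $\cZ_n$, and we apply the claim for $n-1$.

We obtain a derivation
\[
D_A:\cO(A)^p\longrightarrow\Omega^1(A)/d\cO(A).
\]
If $D_A(F|_Z)=0$, then $F$ extends after a correction by $\hbar^{n-1}\cO(A)$. In the same way we get a derivation $D_U$ on $\cO(U)^p$, compatible with $D_A$.

The derivation $D_U$ kills $R_0$, and its target is torsion free. By Lemma \ref{degree}, $D_U=0$. The target of $D_A$ injects into that of $D_U$, so $D_A=0$. This completes the induction.

The corrections converge $\hbar$-adically, which gives the statement on $R_0$. For $\cZ$, we take homogeneous components and apply (\ref{alg}).
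\epf

\section{The main result, the fibers of the $p$-Hitchin map, and a speculation}

\subsection{The $p$-Hitchin map}

\begin{tm}\label{main}
Let $Z$ be a variety of Hitchin type. The ring $\Lambda$ of {\rm\S\ref{modp}} can be chosen so that the following holds over every algebraically closed $\Lambda$-field $k$ of characteristic $p>0$.
\begin{enumerate}
\item[\rm(a)] We have $\cO(\cZ)=k[F_1,\ldots,F_m,\hbar]$, with $F_i$ of weight $pd_i$ and $F_i|_Z=f_i^p$. The map
\[
h^{\dR}=(F_1,\ldots,F_m):Z^{\dR}\longrightarrow A^{(p)}
\]
is the affine reduction of $Z^{\dR}$. It is projective and flat, and its general fiber is a smooth Lagrangian Abelian variety.
\item[\rm(b)] For $\ell\neq p$, the restriction maps
\[
H^*(Z,\Q_\ell)\longleftarrow H^*(\cZ,\Q_\ell)\longrightarrow H^*(Z^{\dR},\Q_\ell)
\]
are isomorphisms, and they identify $\mathscr P_Z$ with $\mathscr P_{Z^{\dR}}$.
\item[\rm(c)] Suppose all $d_i\geq2$. The $F_i$ can be chosen so that $h^{\dR}$ and $h^{(p)}:Z^{(p)}\to A^{(p)}$ are \'etale locally isomorphic over a dense open subset of $A^{(p)}$. On the fibers, the polarization defined by $L$ corresponds to $p$ times the one defined by $L^{(p)}$.
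\end{enumerate}
\end{tm}

\noindent{\em Proof of} (a).
Proposition \ref{lift} provides the $F_i$. Together with $\hbar$ they freely generate $\cO(\cZ)$, since the weights are bounded below. Let
\[
\pi=(F,\hbar):\cZ\longrightarrow A^{(p)}\times\A^1.
\]
Embed $\cZ$ equivariantly as a dense open subset of a normal variety $\cZ'$, projective over the target of $\pi$. Then $\cO(\cZ')=k[F,\hbar]$, so the fibers of $\cZ'$ are connected.

The set $\pi^{-1}(0)=h^{-1}(0)$ is complete, and it is open in the fiber of $\cZ'$ over $0$. Hence it is the whole fiber. The image of $\cZ'\setminus\cZ$ is thus closed, invariant and misses the origin. So it is empty, and $\pi$ is projective.

By semicontinuity and equivariance, all fibers of $\pi$ have dimension $m$. Since source and target are nonsingular, $\pi$ is flat.

The closed subscheme $\cX\subseteq\cZ\times_{k[F,\hbar]}R$ has no $\hbar$-torsion. It is everything modulo $\hbar$, because $R_0=\cO(U)^p$. By properness it is everything. By Lemma \ref{degree}, the generic fiber of $\pi$ becomes $\cY_{K'}$ over $K'$. So it is a torsor under an Abelian variety. By Proposition \ref{torsion}, the de Rham classes $[\omega]$ and $c_1(L)$ vanish on it. In particular, it is Lagrangian. By equivariance, all of this passes to the slice $\hbar=1$.
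\epf

\subsection{``$\mathscr P_Z=\mathscr P_{Z^{\dR}}$''}

Once $\pi$ is available, the comparison is of the kind carried out in \cite{dCZ} for moduli of connections.

\medskip
\noindent{\em Proof of} (b).
The attracting strata of $\cZ$ are bundles of affine spaces over the fixed components. Along the fixed locus, $d\hbar$ is nonzero and has positive weight. So $\hbar$ is part of a system of homogeneous fiber coordinates on each stratum. The strata therefore meet every fiber of $\hbar$ transversally, in bundles of affine spaces over the same components. Comparing Gysin sequences, we see that restriction to any fiber of $\hbar$ is an isomorphism in cohomology.

By the decomposition theorem \cite{BBD}, we have
\[
R\pi_*\Q_\ell[m+1]\simeq\bigoplus_jM_j[-j],
\]
with $M_j$ perverse. Since $\hbar$ is smooth and $\pi$ is proper, the $M_j$ have no vanishing cycles along any fiber of $\hbar$. Their restrictions to such a fiber, shifted by $-1$, are therefore perverse.

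Hence the restricted decomposition splits the perverse Leray filtration of that fiber. For $\hbar=1$ this filtration is $\mathscr P_{Z^{\dR}}$. For $\hbar=0$ it is $\mathscr P_Z$, because $A\to A^{(p)}$ is a finite universal homeomorphism.
\epf

\subsection{The fibers of $h^{\dR}$ are Frobenius twists}\label{fibers}

In this section we assume that all $d_i\geq2$. The general fibers of $\pi$ tend to Frobenius twists as $\hbar\to0$. We show that, in suitable coordinates, their moduli do not depend on $\hbar$.

Set $q=\hbar^p$ and $B=\Spec k[F,q]$. The group $\Gm/\mu_p\simeq\Gm$ acts on $B$. On $B$ we count weights for this group, so that $F_i$ has weight $d_i$ and $q$ has weight one.

Over a dense invariant open subset of $\{\hbar\neq0\}$, the map $\pi$ is a torsor under an equivariant Abelian scheme. The group $\mu_p$ acts freely there. So the Abelian scheme descends to an equivariant Abelian scheme $\cP$ over an open subset of $B$.

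Since $c_1(L)$ vanishes in the de Rham cohomology of the generic fiber, the polarization of $L$ induces zero on $H^1_{\dR}$. By Dieudonn\'e theory \cite{Od}, it kills the kernel of $p$. So it equals $p\lambda$ for a polarization $\lambda$ of $\cP$.

Let $\mathcal H\subset H^1_{\dR}(\cP)$ be the bundle of invariant $1$-forms, and let $\nabla$ be the Gauss--Manin connection. Let $\xi$ be a vector field on $B$ with $\xi(q)=0$. We view it as a field on $A^{(p)}\times\A^1$ which kills $\hbar$, and we lift it locally to a field $\tilde\xi$ on $\cZ$. We set
\[
\kappa(\xi)=\hbar^{p-1}\,\iota_{\tilde\xi}\,\omega\,\big|_{\rm fiber}.
\]
The form $\hbar^{p-1}\omega$ is $\mu_p$-invariant. So $\kappa$ is a map from such fields to $\mathcal H$, and it raises weights by one.

\begin{lm}\label{good}
The polarized Abelian scheme $(\cP,\lambda)$ extends over the generic point of the divisor $\{q=0\}=A^{(p)}$. There the $\kappa(\partial/\partial F_i)$ form a basis of $\mathcal H$, and the geometric fiber is that of $(Z^{(p)},L^{(p)})$.
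\end{lm}
\pf
The extension $k(F,\hbar)$ of $k(F,q)$ is purely inseparable, and $R_{(\hbar)}$ is unramified over $k[F,\hbar]_{(\hbar)}$. The extension $Q_{(\hbar)}$ of $R_{(\hbar)}$ has degree $p^m$, with purely inseparable residue extension. Over it $\cP$ has good reduction, since $\cY$ is smooth.

Therefore the inertia group at $q=0$ acts on the $\ell$-adic Tate module through a finite $p$-group. Choose $\ell$ to be a primitive root modulo $p$. As $p-1>2m$, the group ${\rm GL}_{2m}(\mathbb Z_\ell)$ has no element of order $p$. So inertia acts trivially, and $\cP$ has good reduction \cite[\S7.4]{BLR}. The special fiber is identified by Lemma \ref{twisted}.

On $\widehat\cW$, every global function is a series in $\hbar$ whose coefficients are polynomials in $y$ over $\cO(U)$. Let $c_i\in Q$ be the restriction of $F_i$ to $\cY$, and write
\[
F_i-c_i=\hbar^aG(y)+O(\hbar^{a+1}),\qquad G\neq0,\quad G(0)=0.
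\]
Restrict to a general fiber of $T\to X$, and expand $F_i$ in the variables $\tilde f_j-u_j=\hbar x_j$. The coefficient of $\hbar^r$ has degree at most $r$ in $x$. For $r=p$, its part of degree $p$ is $x_i^p$.

By Lemma \ref{twisted}(1), $G(y)$ has degree $p\deg G$ in $x$. It follows that $a=p$ and $G=y_i$. We may therefore take $y_i=(F_i-c_i)/\hbar^p$. Then on $\cY$ we have
\[
\kappa(\partial/\partial F_i)=\iota_{\partial/\partial y_i}\sigma.
\]
These forms are a basis, because $\sigma$ is symplectic and the fibers of $y$ are Lagrangian.
\epf

\begin{lm}\label{ks}
The $F_i$ can be chosen so that the Kodaira--Spencer class of $\cP$ along $\partial/\partial q$ vanishes.
\end{lm}
\pf
Let $\beta$ be as in Proposition \ref{torsion}. Define a vector field $v$ on $\cZ$ by $\iota_v\omega=\beta$ and $v(\hbar)=0$. It acts on $\cO(\cZ)$. The function $v(F_i)$ is $\mu_p$-invariant, and it vanishes on $Z$ because $F_i|_Z$ is a $p$-th power. So it is divisible by $q$ in $k[F,q]$. Thus $v/q$ induces a polynomial vector field $e$ on $B$, of weight zero, with $e(q)=0$.

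The restriction of $\beta/\hbar$ to the fibers is a section $\tau$ of $\mathcal H$ of weight one. From the definition of $v$, and from $d(\beta/\hbar)=\hbar^{p-1}\omega$, we get
\[
\tau=\kappa(e),\qquad \nabla_\xi\tau=\kappa(\xi)\quad\hbox{whenever }\xi(q)=0.
\]
The vector field of the action on $B$ is $e'+q\,\partial/\partial q$, where $e'=\sum d_iF_i\,\partial/\partial F_i$. Since $\cP$ is equivariant, $\nabla$ along this field multiplies a homogeneous section by its weight. Applying this to $\tau$ gives
\[
\kappa(e-e')=q\,\nabla_{\partial/\partial q}\tau.
\]
By Lemma \ref{good}, $\tau=\kappa(e)$ and $\nabla$ are regular at the generic point of $q=0$, and $\kappa$ is invertible there. So $e-e'$ is divisible by $q$. Hence
\[
w=\frac{\partial}{\partial q}+\frac{e'-e}{q}
\]
is a polynomial vector field of weight $-1$ with $w(q)=1$.

The Kodaira--Spencer class of $\cP$ vanishes along the field of the action, by equivariance. It vanishes along $e$, which lifts to the global field $v/q$. So it vanishes along $w$.

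Finally, replace $F_i$ by
\[
\sum_{j=0}^{d_i}\frac{(-q)^j}{j!}\,w^j(F_i).
\]
This makes sense because $d_i<p$. The new $F_i$ are killed by $w$, so that $w=\partial/\partial q$ in the new coordinates.
\epf

In characteristic $p$, Lemma \ref{ks} still allows the moduli to depend on $q^p$. We rule this out by bounding degrees.

Consider the moduli stack of Abelian varieties of dimension $m$ with a polarization of the same degree as $L|_{X_b}$. The theory of the minimal compactification \cite{FC,Lan} gives integers $N$ and $r$, and finitely many modular forms $s$ of weight $r$ over $\mathbb Z[1/N]$, with two properties. They immerse the coarse moduli space in projective space, in every characteristic prime to $N$. They also take integral values on semi-Abelian degenerations over discrete valuation rings. These data depend only on $(Z,L)$. We localize $\Lambda$ so that
\[
p\nmid N,\qquad p>r\sum_i(d_i-1).
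\]
Set $\eta=\kappa(\partial/\partial F_1)\wedge\cdots\wedge\kappa(\partial/\partial F_m)$, and write $s(\cP,\lambda)=P_s\,\eta^{\otimes r}$.

\begin{lm}\label{poly}
Each $P_s$ is a polynomial in $F$ and $q$, of degree less than $p$ in $q$.
\end{lm}
\pf
The rational function $P_s$ has weight $r\sum(d_i-1)$. So it is enough to show that it has no poles. There is none along $q=0$, by Lemma \ref{good}.

Let $D$ be the local ring of a prime divisor of $A^{(p)}\times\Gm$. Up to a unit, $\eta$ is $\omega^m/dF_1\wedge\cdots\wedge dF_m$. So it generates the relative dualizing sheaf of $\cZ_D$.

By \cite{Ku}, there is a discrete valuation ring $D'$ dominating $D$, in a finite extension of $\Frac D$, over which the generic fiber is an Abelian variety with semi-Abelian reduction and has a projective regular semistable model $\mathcal M$. Let $\eta'$ generate the invariant top forms of the N\'eron model. By the N\'eron mapping property, $\eta'$ is regular on the smooth locus of $\mathcal M$. The complement of that locus has codimension at least two. So $\eta'$ is a section of the relative dualizing sheaf of $\mathcal M$.

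The birational map from the normalization of $\cZ_{D'}$ to $\mathcal M$ is defined in codimension one. As $\mathcal M$ is regular, $\eta'$ pulls back to a dualizing section on the normalization. Taking the trace, we see that it is a dualizing section on $\cZ_{D'}$. Therefore $\eta'\in D'\eta$. Since $s(\cP,\lambda)\in D'\eta'^{\otimes r}$, we conclude that $P_s\in D'$.
\epf

\noindent{\em Proof of} (c).
Choose the $F_i$ as in Lemma \ref{ks}. The ratios $P_s/P_{s'}$ are functions of the moduli of $(\cP,\lambda)$, so they are killed by $\partial/\partial q$. Written in lowest terms over $k(F)$, such a ratio is a quotient of polynomials in $q^p$. By Lemma \ref{poly} these have degree less than $p$ in $q$. So the ratio does not depend on $q$.

Hence the map from $B$ to the coarse moduli space does not depend on $q$. We compare $q=1$ with $q=0$ and use Lemma \ref{good}. We find that the geometric generic fibers of $h^{\dR}$ and of $h^{(p)}$, polarized by $\lambda$ and by $L^{(p)}$, are isomorphic.

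The scheme of isomorphisms between two polarized Abelian schemes is finite and unramified over the base. Here it is dominant, so it is \'etale and surjective over a dense open set. Torsors under Abelian schemes are \'etale locally trivial, and (c) follows.
\epf

\subsection{Speculating on the singular fibers and on weights}\label{spec}

Parts (a) and (b) apply to both examples of \cite{Ex}. Part (c) applies to their variants without functions of weight one. These are the moduli of traceless Higgs bundles with fixed determinant of coprime degree, and the fibers of the summation map on the Hilbert schemes.

For moduli of connections, the isomorphism in (c) extends over the whole base \cite{Gr,CZ}, at the cost of changing the degree of the bundles. We expect in general that $h^{\dR}$ is \'etale locally isomorphic, over all of $A^{(p)}$, to the Frobenius twist of a variety of Hitchin type with the same general fibers as $Z$. We do not know how to prove this.

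Such an extension would bear on the question of \cite{Ex}. By Lemma \ref{twisted}, a general fiber of $h^{\dR}$ specializes onto a fiber of $h$ through the Verschiebung. Composed with the Frobenius, this is multiplication by $p$, which acts by $p^j$ on the $j$-th cohomology group of the fiber. If that operator extended to a ring automorphism of $H^*(Z,\Q_\ell)$, it would be a natural candidate for the Frobenius of a Hodge--Tate partner, with weight $2j$ on the classes of perversity $j$. We leave this open.

\end{document}
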